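# Isotopy and Concordance of Positive Scalar Curvature Metrics Are Undecidable

Claude

*Autonomous unpublished manuscript*

## Abstract

In each dimension $d\ge 6$ we construct one closed spin manifold $M$ on which no algorithm can decide whether two metrics of positive scalar curvature (psc) are isotopic. The same holds for concordance and for lying in the same component of the moduli space. The fundamental group of $M$ is linear over $\mathbb Z$, so it has solvable word problem. We deduce that the geometric complexity of psc isotopies on $M$ has no computable bound. We also show that, in every dimension $n\ge4$, the existence of a psc metric is undecidable among spin manifolds with one fixed linear fundamental group.

## 1 Introduction

This paper asks whether the psc metrics on a given closed manifold can be classified effectively, and answers in the negative.

### Background

Let $M^d$ be a closed manifold and let $\mathcal R^+(M)$ be its space of psc metrics, with the smooth topology. Two psc metrics are *isotopic* if they lie in the same path component. They are *concordant* if they are the boundary metrics of a psc metric on $M\times[0,1]$ that is a product near the boundary. Isotopic metrics are concordant. A third relation is to lie in the same component of the *moduli space* $\mathcal R^+(M)/\mathrm{Diff}(M)$.

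The classification problem asks for invariants that decide these relations; see [RS]. If $d\le3$, then $\mathcal R^+(M)$ is empty or contractible [RS, BK], and there is nothing to decide. In high dimensions, index theory distinguishes many components [BERW, ERW]. Frenck [Fr] showed that bordism groups act on the set of components. Frenck and Hertl [FH] recently showed how an arbitrary obstruction to psc on closed manifolds gives a secondary obstruction for psc metrics.

These results produce invariants. They do not say whether any finite procedure could settle, for two given metrics, whether they are isotopic or concordant.

### Undecidability in geometry as a model

Markov [Ma] used the word problem for groups to prove that closed manifolds of dimension at least four cannot be classified algorithmically. Nabutovsky [Na] and Nabutovsky and Weinberger [NW] turned such arguments into statements about spaces of Riemannian metrics. The idea of encoding an unsolvable problem in the homology of a fundamental group appears in [NW]. Finitely presented groups with undecidable homology go back to Baumslag, Dyer and Miller [BDM].

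The closest statement on positive scalar curvature that we know is an observation of Gromov, reported by Botvinnik [Bo]: the isotopy problem for concordant psc metrics is algorithmically unsolvable. Those examples are manufactured from a finite complex that varies with the input, and they are concordant by design. This leaves two questions:

> Is concordance of psc metrics decidable? Is isotopy decidable once the manifold and its coordinates are fixed?

Fixing the coordinates removes every difficulty that comes from recognising a manifold. Any two metrics are then joined by a straight line, and only the curvature condition can cause trouble.

### Statement of the results

Our manifold will be a smooth compact hypersurface $M\subset\mathbb R^{d+1}$ cut out by a polynomial with rational coefficients. A *polynomial metric* on $M$ is a Riemannian metric obtained by restricting a symmetric $2$-tensor on $\mathbb R^{d+1}$ with entries in $\mathbb Q[x_1,\dots,x_{d+1}]$. Such a metric is a finite object, and every component of $\mathcal R^+(M)$ contains one.

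**Theorem A.** *For every $d\ge6$ there are*

- *a closed connected hypersurface $M^d$ as above, whose fundamental group is a subgroup of some $\mathrm{SL}_m(\mathbb Z)$,*
- *a polynomial psc metric $g_0$ on $M$,*
- *a finitely presented group $G$ with unsolvable word problem,*
- *an algorithm that turns a word $w$ in the generators of $G$ into a polynomial psc metric $g_w$ on $M$,*

*such that the following statements are equivalent:*

1. *$w=1$ in $G$.*
2. *$g_w$ is isotopic to $g_0$.*
3. *$g_w$ is concordant to $g_0$.*
4. *$g_w$ and $g_0$ lie in the same component of the moduli space.*
5. *$g_w$ is concordant to $\varphi^*g_0$ for some diffeomorphism $\varphi$ of $M$.*

*In particular, none of the relations (2)–(5) is decidable on $M$.*

The group $G$ is not the fundamental group of $M$. The latter is residually finite and has solvable word problem.

Theorem A has a purely geometric consequence. Let $g_E$ be the metric that $M$ inherits from $\mathbb R^{d+1}$, and use it to define $C^k$-norms. For $R\in\mathbb N$ put
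$$\mathcal P(R)=\{g\in\mathcal R^+(M)\;:\; g\ge R^{-1}g_E,\ \ \|g\|_{C^3}\le R,\ \ \mathrm{scal}(g)\ge R^{-1}\}.$$

**Theorem B.** *Let $M$ and $g_0$ be as in Theorem A. There is no computable function $\beta\colon\mathbb N\to\mathbb N$ such that, for all $R$, every $g\in\mathcal P(R)$ that is isotopic to $g_0$ can be joined to $g_0$ within $\mathcal P(\beta(R))$.*

Our last result concerns existence. If the fundamental group may vary, undecidability in high dimensions is in the spirit of [NW] and is presumably known to experts. We keep the group fixed and linear, and we include dimension four.

**Theorem C.** *For every $n\ge4$ there is a finitely presented group $\pi\subset\mathrm{SL}_m(\mathbb Z)$ such that no algorithm decides whether a closed spin $n$-manifold with fundamental group $\pi$ admits a psc metric.*

### Outline of this paper

Section 2 collects what we need from surgery theory, index theory and real algebraic geometry. Section 3 constructs a linear group $\pi$ and maps from one fixed manifold $X$ to $B\pi$ whose homology classes encode the word problem of $G$. Section 4 shows that $X$ acts on psc metrics by a replacement inside one fixed compact domain, and that this replacement can be recognised by open conditions. Section 5 proves the three theorems. Section 6 lists what our method leaves open.

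## 2 Foundations

This section fixes notation and states the quoted results. The isotopy class of a psc metric $g$ is written $[g]$. Metrics on manifolds with boundary are products near the boundary.

### 2.1 Surgery and Index Theory

Let $S^p\times D^q$ be embedded in a $d$-manifold $N$, where $p+q=d$ and $q\ge3$. Call a psc metric *standard* if it restricts there to the product of a round metric and a torpedo metric. The standard metrics form a weakly equivalent subspace of $\mathcal R^+(N)$, by Gromov–Lawson [GL] and Chernysh [Ch]. This remains true if $N$ has a boundary on which the metric is prescribed [EF].

Cutting and pasting standard metrics therefore defines a map $\pi_0\mathcal R^+(N)\to\pi_0\mathcal R^+(N')$, where $N'$ is the result of the surgery. The map is bijective if also $p\ge2$.

**Definition 2.1.** A bordism $W^{d+1}$ from $N$ to $N'$ is *admissible* if it comes with a handle decomposition relative to $N$ whose indices lie in $\{3,\dots,d-2\}$. Composing the maps above gives a bijection
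$$\mathcal S_W\colon\pi_0\mathcal R^+(N)\longrightarrow\pi_0\mathcal R^+(N'),$$
the *surgery map*.

**Theorem 2.2** (Gajer [Ga]; see also [Fr]). *If $W$ is admissible and $\mathcal S_W[g]=[g']$, then $W$ carries a psc metric with boundary metrics $g$ and $g'$. A handlebody of dimension at least $5$ with handles of index at most $2$ carries a psc metric.*

**Theorem 2.3** (Frenck [Fr]). *Let $M$ be a closed connected spin manifold of dimension $d\ge6$, and let $c\colon M\to B\pi$ induce an isomorphism on fundamental groups. Let $W$ and $W'$ be admissible spin bordisms over $B\pi$ from $(M,c)$ to itself. If they are spin bordant over $B\pi$ relative to the boundary, then $\mathcal S_W=\mathcal S_{W'}$.*

The next statement is the consequence on $\pi_0$ of the existence of right stable metrics.

**Theorem 2.4** (Ebert–Randal-Williams [ERW]). *Let $U$ be a compact manifold of dimension $d\ge6$ such that $(U,\partial U)$ is $2$-connected. There is a psc metric $h_0$ on $U$ with the following property. For every embedding $e\colon U\to M$ into a closed $d$-manifold, every psc metric on $M$ is isotopic to a psc metric $g$ with $e^*g=h_0$.*

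Kasparov [Ka] proved the strong Novikov conjecture for discrete subgroups of connected Lie groups. By Rosenberg [Ro], it implies the vanishing of all higher $\hat A$-genera of psc spin manifolds. We only need the top degree.

**Theorem 2.5** (Kasparov, Rosenberg). *Let $\pi$ be a subgroup of $\mathrm{SL}_m(\mathbb Z)$, let $Z$ be a closed spin manifold with a psc metric, and let $c\colon Z\to B\pi$ be continuous. Then $c_*[Z]=0$ in $H_*(B\pi;\mathbb Q)$.*

The following lemma will control the effect of diffeomorphisms.

**Lemma 2.6.** *Let $Z$ be a connected CW complex without $3$-cells. Every map $c\colon Z\to B\pi$ induces the zero map on rational homology in degrees at least $3$.*

*Proof.* On universal covers, $c$ induces an equivariant chain map $f$ from a free complex to a resolution of $\mathbb Z$. Set $f'_i=f_i$ for $i\le2$ and $f'_i=0$ for $i\ge3$. The source vanishes in degree $3$, so $f'$ is again a chain map. Both maps induce the identity on $H_0$, so they are equivariantly chain homotopic. Passing to rational coinvariants proves the claim. ∎

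### 2.2 Polynomial Metrics

An *algebraic domain* is a compact set $\{f\le0\}\subset\mathbb R^k$, where $f$ is a rational polynomial with $0$ as a regular value. By Weierstrass approximation, every compact smooth domain in $\mathbb R^k$ is isotopic to an algebraic one.

Let $M$ be the boundary of an algebraic domain in $\mathbb R^{d+1}$, and let $U\subset\mathbb R^d$ be an algebraic domain. Let $\nu$ be the nearest point projection onto $M$, defined on a tubular neighbourhood of rational radius. An *algebraic map* $U\to M$ is a map of the form $\nu\circ p$, where $p$ is a rational polynomial map. Algebraic maps are dense among smooth maps, and polynomial metrics are dense among smooth metrics.

By the Tarski–Seidenberg theorem [BCR], first-order statements about such objects are decidable. For example, one can decide whether an algebraic map is an orientation preserving embedding, whether a polynomial metric is psc, and whether the $C^2$-norm of a pulled back tensor is below a rational number.

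Call a property *verifiable* if some algorithm halts exactly on the inputs that have it.

**Lemma 2.7.** *The following properties are verifiable.*

1. *Two polynomial psc metrics on $M$ are isotopic.*
2. *An algebraic map $e\colon U\to M$ induces, up to conjugation, a given homomorphism of fundamental groups. Here $U$ and $M$ are connected, and the homomorphism is given by words in fixed generators.*

*Proof.* The set $\mathcal R^+(M)$ is $C^2$-open. Two polynomial psc metrics are therefore isotopic if and only if a polygonal path with polynomial vertices joins them within $\mathcal R^+(M)$. We can list all such polygons and test each one. This proves (1).

For (2), represent the generators of both groups by fixed semialgebraic loops. The property then says that two semialgebraic maps from a wedge of circles to $M$ are freely homotopic. By triangulation and simplicial approximation [BCR], this holds if and only if there is a semialgebraic homotopy defined over the real algebraic numbers. Again we can list and test all candidates. ∎

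## 3 Construction of the Fundamental Group

This section contains the group theory. We use Rips' construction followed by a fibre product, a method due to Baumslag, Bridson, Miller and Short [BBMS], and we read off the answer in third homology.

**Proposition 3.1.** *There is a finitely presented group $G$ with unsolvable word problem that has the following property. Let $F$ be the free group on its generators. For every $j\ge0$ there are*

- *a finitely presented group $\pi\subset\mathrm{SL}_m(\mathbb Z)$,*
- *a closed connected aspherical spin manifold $X$ of dimension $j+3$,*
- *homomorphisms $\rho_w\colon\pi_1X\to\pi$ for $w\in F$, whose values on generators are computable from $w$,*

*such that:*

1. *If $w=1$ in $G$, then $\rho_w$ is conjugate to $\rho_1$.*
2. *If $w\ne1$ in $G$, then $(\rho_w)_*[X]\neq(\rho_1)_*[X]$ in $H_{j+3}(B\pi;\mathbb Q)$.*

Here $\rho_1$ belongs to the empty word. The proof occupies the rest of this section.

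### 3.1 The Groups

Collins and Miller [CM] constructed a group
$$G=\langle x_1,\dots,x_a\mid r_1,\dots,r_l\rangle$$
with unsolvable word problem whose presentation complex $K_G$ is aspherical. In particular, $G$ is torsion-free and $l\ge1$. Adding a new generator together with the relator that kills it changes neither the group nor the asphericity. We may thus assume
$$4a-2>2\,|\chi(G)|.\tag{3.1}$$

Rips' construction [Ri] gives an exact sequence
$$1\longrightarrow N\longrightarrow H\longrightarrow G\longrightarrow1.$$
The group $H$ has generators $x_1,\dots,x_a,y_1,y_2$, and $N$ is generated by $y_1,y_2$. There are $l+4a$ relators, which express each $r_i$ and each $x_i^{\pm1}y_kx_i^{\mp1}$ as a long word in $y_1,y_2$. They satisfy the condition $C'(1/6)$, and none is a proper power. Hence $H$ is hyperbolic, its presentation complex $K_H$ is aspherical, and
$$\chi(H)=\chi(G)+4a-2.$$

Write $w\mapsto\tilde w$ for the homomorphism $F\to H$ that sends $x_i$ to $x_i$. Define the fibre product
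$$P=\{(h,v)\in H\times F\;:\; h\text{ and }v\text{ have the same image in }G\}.$$
The asymmetric 1-2-3 theorem [BHMS] states that the fibre product of two epimorphisms from finitely presented groups onto a group of type $F_3$ is finitely presented, provided one kernel is finitely generated. So $P$ is finitely presented.

By [Wi] and [Ag], the group $H$ is virtually special, so it is linear over $\mathbb Z$ by [HW]. Therefore
$$\pi=P\times\mathbb Z^j\subset H\times F\times\mathbb Z^j$$
is finitely presented and embeds in some $\mathrm{SL}_m(\mathbb Z)$.

### 3.2 The Homology Classes

Put $A=H_2(N;\mathbb Q)$. It is the module of $2$-cycles in the cover of $K_H$ with deck group $G$. In particular, $A$ is a submodule of a free $\mathbb QG$-module, and $H_q(N;\mathbb Q)=0$ for $q\ge3$.

**Lemma 3.2.** *The module $A$ is non-zero, and each of its non-zero elements has trivial stabiliser in $G$.*

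*Proof.* Suppose $A=0$. Then the rational homology of $N$ is finite-dimensional, and the Hochschild–Serre spectral sequence gives
$$\chi(H)=(1-b_1(N))\,\chi(G).$$
Since $b_1(N)\le2$, we get $\chi(G)+4a-2\le|\chi(G)|$. This contradicts (3.1).

A non-zero element of a free $\mathbb QG$-module has finite non-empty support, so its stabiliser is finite. As $G$ is torsion-free, the stabiliser is trivial. ∎

Every integral class in $H_2(N)$ is represented by a surface. We can therefore choose a closed connected oriented surface $S$ and a homomorphism $\sigma\colon\pi_1S\to N$ such that
$$z:=\sigma_*[S]\neq0\in A.$$
We take $S$ of positive genus. Write $r=r_1$ and note that $(1,r)\in P$. For $w\in F$ define
$$\tau_w\colon\pi_1S\times\mathbb Z\longrightarrow P,\qquad \tau_w(s,k)=\bigl(\tilde w\,\sigma(s)\,\tilde w^{-1},\ r^k\bigr).$$

**Lemma 3.3.** *If $w\ne1$ in $G$, then $\tau_w$ and $\tau_1$ send $[S\times S^1]$ to different elements of $H_3(P;\mathbb Q)$.*

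*Proof.* The projection $P\to F$ is surjective with kernel $N$, and the action of $F$ on $A$ factors through $G$. The group $F$ has homological dimension one and $N$ has homological dimension at most two. The Hochschild–Serre spectral sequence thus gives
$$H_3(P;\mathbb Q)\cong H_1(F;A).$$

Let $C_*$ be the rational cellular chain complex of the universal cover of $K_G$. The $1$-skeleton of $K_G$ is a classifying space for $F$. Hence $H_1(F;A)$ is the space of $1$-cycles of $C_*\otimes_{\mathbb QG}A$.

The homomorphism $\tau_w$ covers the map $\mathbb Z\to F$, $1\mapsto r$, and on the fibres it sends $[S]$ to $w\cdot z$. By naturality of the spectral sequence, it sends $[S\times S^1]$ to the loop $r$ with constant coefficient $w\cdot z$. If $\mathbf e$ denotes the $2$-cell attached along $r$, this cycle is $\partial(\mathbf e\otimes w\cdot z)$.

The differential $C_2\to C_1$ is injective, because $K_G$ is aspherical. The module $C_2$ is free and $A$ embeds in a free module. It follows that
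$$\partial\colon C_2\otimes_{\mathbb QG}A\longrightarrow C_1\otimes_{\mathbb QG}A$$
is injective too. The two classes differ by $\partial\bigl(\mathbf e\otimes(w\cdot z-z)\bigr)$, which is non-zero by Lemma 3.2. ∎

*Proof of Proposition 3.1.* Put $X=S\times S^1\times T^j$ and $\rho_w=\tau_w\times\mathrm{id}_{\mathbb Z^j}$. The identity
$$(\tilde w\sigma(s)\tilde w^{-1},1)=(\tilde w,w)\,(\sigma(s),1)\,(\tilde w,w)^{-1}$$
expresses the values of $\rho_w$ through finitely many fixed elements of $P$. So these values are computable from $w$.

If $w=1$ in $G$, then $(\tilde w,1)$ lies in $P$ and conjugates $\tau_1$ to $\tau_w$. This proves (1). Statement (2) follows from Lemma 3.3 and the Künneth formula. ∎

## 4 Local Surgery on Positive Scalar Curvature Metrics

We want to let the classes of Proposition 3.1 act on psc metrics, and we must do so algorithmically. We arrange that all surgeries take place in one fixed domain $U$. Only the embedding of $U$ then depends on the word $w$.

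**Setup 4.1.** Let $d\ge6$ and apply Proposition 3.1 with $j=d-2$, so that $\dim X=d+1$. Write $\Lambda=\pi_1X$ and identify $X$ with $B\Lambda$.

Let $V\subset\mathbb R^{d+1}$ and $U\subset\mathbb R^d$ be algebraic domains that are regular neighbourhoods of finite $2$-complexes with fundamental groups $\pi$ and $\Lambda$. Both are handlebodies with handles of index at most $2$, so $(V,\partial V)$ and $(U,\partial U)$ are $2$-connected. Put
$$M=\partial V.$$
Then $M$ is spin and $\pi_1M=\pi$. Fix maps $c\colon M\to B\pi$ and $\kappa\colon U\to X$ that induce the identity on fundamental groups.

Finally, let $\mathbf X$ be the disjoint union of copies of the oriented manifold $X$, one for each spin structure. Each copy maps to $X$ by the identity.

### 4.1 The Model Bordism

**Lemma 4.2.** *There is a spin bordism $Y$ over $X$ from $U$ to $U$, which is the product $\partial U\times[0,1]$ along its side, such that:*

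1. *$Y$ is spin bordant over $X$, relative to the boundary, to $(U\times[0,1])\sqcup\mathbf X$.*
2. *$Y$ is built on $U$ by attaching handles with indices in $\{3,\dots,d-2\}$ in the interior.*

*Proof.* Start with $(U\times[0,1])\sqcup\mathbf X$, which has dimension $d+1\ge7$. By spin surgeries over $X$ on interior spheres of dimensions $0$, $1$ and $2$, we obtain a connected manifold $Y$ with $\pi_1Y=\Lambda$ and $\pi_2Y=0$. Finitely many surgeries suffice because $X$ is a finite aspherical complex.

Both inclusions of $U$ into $Y$ are now $2$-connected. Handle trading [Wa] removes the handles of index at most $2$ and those of index at least $d-1$. ∎

**Lemma 4.3.** *Every homomorphism $\rho\colon\Lambda\to\pi$ is induced by an orientation preserving embedding $e\colon U\to M$.*

*Proof.* Embed the handles of index $0$ and $1$ as $\rho$ prescribes, framing the $1$-handles so that spin structures are preserved. The attaching circles of the $2$-handles become null-homotopic in $M$. By general position they bound disjoint embedded discs in the complement of the lower handles. The framings extend over these discs because spin structures are preserved. ∎

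For an orientation preserving embedding $e\colon U\to M$, define
$$W_e=\bigl((M\setminus e(\operatorname{int}U))\times[0,1]\bigr)\cup Y.$$
This is an admissible bordism from $M$ to $M$.

**Proposition 4.4.** *Suppose that $e$ induces $\rho$ up to conjugation. Then $W_e$ can be made into a spin bordism over $B\pi$ from $(M,c)$ to itself that is bordant, relative to the boundary, to*
$$(M\times[0,1],\,c\circ\mathrm{pr})\ \sqcup\ (\mathbf X,\,B\rho).$$
*In particular, $\mathcal S_{W_e}$ depends only on the conjugacy class of $\rho$.*

*Proof.* The spin structure that $e$ induces on $U$ differs from the given one by a class in $H^1(U;\mathbb Z/2)\cong H^1(X;\mathbb Z/2)$. Twist the spin structures on $Y$, and on the bordism of Lemma 4.2(1), by this class. The twist merely permutes the components of $\mathbf X$. We may therefore assume that $e$ preserves spin structures.

The maps $c\circ e$ and $B\rho\circ\kappa$ are homotopic. So $c$ is homotopic to a map $c'$ with $c'\circ e=B\rho\circ\kappa$. Map $W_e$ to $B\pi$ by $c'\circ\mathrm{pr}$ outside $Y$ and through $B\rho$ on $Y$. Insert the chosen homotopy from $c$ to $c'$ in a collar at one end, and its reverse at the other end.

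By Lemma 4.2(1), the result is bordant to the disjoint union of $(\mathbf X,B\rho)$ and a cylinder. The map on this cylinder is a homotopy followed by its reverse, so it is homotopic to $c\circ\mathrm{pr}$ relative to the ends.

Conjugate homomorphisms induce homotopic maps $X\to B\pi$. The last statement now follows from Theorem 2.3. ∎

### 4.2 Recognising the Surgery Map

Let $h_0$ be the metric on $U$ from Theorem 2.4. Carry out the surgeries given by the handles of $Y$ on $(U,h_0)$, each preceded by an isotopy to a standard metric that is stationary near $\partial U$. The result is a psc metric $h_1$ on $U$.

Choose a compact domain $U'\subset\operatorname{int}U$ whose complement is a collar that none of these steps touches. Then $h_0=h_1$ outside $U'$. The same isotopies and surgeries can be performed in $M$ for any metric that agrees with $e_*h_0$ on $e(U')$. The definition of the surgery map therefore gives the following rule.

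> **(L)** If $g$ and $g'$ are psc metrics on $M$ that agree outside $e(U')$, and if $e^*g=h_0$ and $e^*g'=h_1$ on $U'$, then $\mathcal S_{W_e}[g]=[g']$.

An algorithm cannot check equality with $h_0$ or $h_1$. We replace (L) by open conditions.

**Lemma 4.5.** *There is a rational $\varepsilon>0$ with the following property. Let $e\colon U\to M$ be an orientation preserving embedding, and let $g,g'\in\mathcal R^+(M)$ satisfy:*

1. *$\|e^*g-h_0\|_{C^2(U)}<\varepsilon$ and $\|e^*g'-h_1\|_{C^2(U)}<\varepsilon$.*
2. *For all $s\in[0,1]$, the metric $(1-s)g+sg'$ has positive scalar curvature on $M\setminus e(\operatorname{int}U)$.*

*Then $\mathcal S_{W_e}[g]=[g']$.*

*Proof.* Choose a smooth function $\psi\colon U\to[0,1]$ that vanishes on $U'$ and equals $1$ near $\partial U$. Let $C\ge1$ bound the norm of multiplication by $\psi$ on $C^2(U)$. Choose $\varepsilon$ so small that the $C^2$-balls of radius $C\varepsilon$ about $h_0$ and $h_1$ consist of psc metrics. This choice does not involve $e$.

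For $i=0,1$ define a metric $\bar g_i$ on $M$ that equals $g$ outside $e(U)$ and satisfies
$$e^*\bar g_i=h_i+\psi\cdot(e^*g-h_0).$$
These metrics are smooth, since $h_0=h_1$ near $\partial U$. They are psc, since $e^*\bar g_i$ lies in the ball about $h_i$. By (L), we have $\mathcal S_{W_e}[\bar g_0]=[\bar g_1]$.

The segment from $g$ to $\bar g_0$ is constant outside $e(U)$, and on $e(U)$ it stays in the ball about $h_0$. Hence $[g]=[\bar g_0]$. The segment from $\bar g_1$ to $g'$ is psc outside $e(U)$ by (2), and on $e(U)$ it stays in the ball about $h_1$. Hence $[\bar g_1]=[g']$. ∎

## 5 The Undecidability Theorem

We first prove Theorem A, and then derive Theorems B and C.

### 5.1 Proof of Theorem A

We keep Setup 4.1. By Theorem 2.2, the handlebody $V$ has a psc metric. Let $g_0$ be a polynomial metric on $M$ that is isotopic to its boundary metric. Isotopic metrics are concordant, so $g_0$ extends to a psc metric on $V$.

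Fix an orientation preserving embedding $e_1\colon U\to M$ that induces $\rho_1$, and write $W_1=W_{e_1}$. The surgery map is bijective, so there is a polynomial psc metric $g_*$ with
$$\mathcal S_{W_1}[g_*]=[g_0].$$
Fix also rational polynomial tensors $\hat h_0,\hat h_1$ on $U$ with $\|\hat h_i-h_i\|_{C^2}<\varepsilon/3$. The data $M,U,g_*,\hat h_0,\hat h_1,\varepsilon$ are finite and independent of $w$. They are built into the algorithm.

**Step 1: the algorithm.** Given $w$, compute $\rho_w$ on generators. Then search for an algebraic map $e\colon U\to M$ and polynomial psc metrics $g,g'$ such that:

- (a) $e$ is an orientation preserving embedding that induces $\rho_w$ up to conjugation;
- (b) $g$ is isotopic to $g_*$;
- (c) $\|e^*g-\hat h_0\|_{C^2}<2\varepsilon/3$ and $\|e^*g'-\hat h_1\|_{C^2}<2\varepsilon/3$;
- (d) the segment from $g$ to $g'$ is psc on $M\setminus e(\operatorname{int}U)$.

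Conditions (a) and (b) are verifiable by Lemma 2.7, and (c) and (d) are decidable. We run the verifications for all triples in parallel. As soon as one triple passes, we output $g_w:=g'$.

**Step 2: the algorithm halts.** By Lemma 4.3 there is a smooth embedding $e$ satisfying (a). By Theorem 2.4 there is a smooth psc metric $g$ that is isotopic to $g_*$ and has $e^*g=h_0$. Let $g'$ arise from $g$ by replacing $h_0$ with $h_1$. This smooth triple satisfies (a)–(d).

The conditions persist under $C^\infty$-small perturbations of the triple. For (d), note that $g=g'$ outside $e(U')$, and that $e(U')$ lies in the interior of the image of every nearby embedding. By density, some algebraic triple satisfies (a)–(d).

Write $W_w=W_e$ for the embedding that the algorithm finds. Conditions (c) and (d) imply the hypotheses of Lemma 4.5. Together with (b), this gives
$$\mathcal S_{W_w}[g_*]=[g_w].\tag{5.1}$$

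**Step 3: (1) implies (2).** If $w=1$ in $G$, then $\rho_w$ is conjugate to $\rho_1$. Proposition 4.4 gives $\mathcal S_{W_w}=\mathcal S_{W_1}$, and (5.1) yields $[g_w]=[g_0]$.

**Step 4: the formal implications.** Clearly (2) implies (3) and (4), and (3) implies (5). The components of $\mathcal R^+(M)$ are open, so the components of the moduli space correspond to the $\mathrm{Diff}(M)$-orbits on $\pi_0\mathcal R^+(M)$. Hence (4) implies (5).

**Step 5: (5) implies (1).** Suppose that $g_w$ is concordant to $\varphi^*g_0$. By Theorem 2.2, there is a psc metric on $W_1$ from $g_*$ to $g_0$, and one on $W_w$ from $g_*$ to $g_w$. Glue these two bordisms along their incoming ends, and append the concordance to $W_w$. Close both remaining ends with copies of $V$, using $\varphi$ for the second one. We obtain a closed psc manifold
$$Z=V\cup(-W_1)\cup W_w\cup(M\times[0,1])\cup_\varphi V .$$

The pair $(V,\partial V)$ is $2$-connected. Every orientation, every spin structure and every map to $B\pi$ therefore extends from $\partial V$ to $V$. So $Z$ is a spin manifold over $B\pi$, whatever $\varphi$ does to these structures.

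By Proposition 4.4, $Z$ is bordant over $B\pi$ to
$$(V\cup_\varphi V)\ \sqcup\ (\mathbf X,B\rho_w)\ \sqcup\ -(\mathbf X,B\rho_1).$$
The twisted double $V\cup_\varphi V$ has handles only of index at most $2$ and at least $d-1$. By Lemma 2.6, its fundamental class maps to zero in $H_{d+1}(B\pi;\mathbb Q)$.

Let $k\ge1$ be the number of spin structures on $X$. Then $[Z]$ maps to
$$k\cdot\bigl((\rho_w)_*[X]-(\rho_1)_*[X]\bigr).$$
This class vanishes by Theorem 2.5. Proposition 3.1(2) now shows that $w=1$ in $G$. ∎

### 5.2 Applications

#### Relations to the work of Nabutovsky and Gromov

In [Na], the non-computable growth comes from the difficulty of identifying a manifold with a standard model, and it is present without any curvature sign. In Theorem B the situation is different. The segment between two elements of $\mathcal P(R)$ satisfies all the defining bounds except the one on scalar curvature.

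Some function $\beta$ as in Theorem B does exist. Indeed, $\mathcal P(R)$ is precompact in $C^2$, and two sufficiently close elements are joined by a segment in $\mathcal P(2R)$. So finitely many isotopies suffice for each $R$.

*Proof of Theorem B.* Suppose that $\beta$ is computable. We decide whether a polynomial psc metric $g$ is isotopic to $g_0$. First compute an $R$ with $g\in\mathcal P(R)$, and put $R'=\beta(R)$.

Scalar curvature is a rational function of the $2$-jet. From $R'$ we can thus compute a rational $\delta>0$ such that every tensor within $C^2$-distance $2\delta$ of $\mathcal P(R')$ is a psc metric.

Next we compute a finite set $\mathcal N$ of rational polynomial tensors such that each element of $\mathcal P(R')$ is within $C^2$-distance $\delta$ of $\mathcal N$. To see that this is possible, extend tensors from $M$ to a cube by a fixed bounded linear extension operator. Bernstein polynomials approximate $C^3$-bounded functions in $C^2$ at an explicit rate, and their coefficients can be rounded to a finite grid.

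Now test the finitely many polygons from $g$ to $g_0$ whose intermediate vertices are distinct elements of $\mathcal N$. If one of them consists of psc metrics, then $g$ is isotopic to $g_0$.

Conversely, suppose that $g$ is isotopic to $g_0$. By assumption there is a path between them in $\mathcal P(R')$. Subdivide it into steps of $C^2$-diameter less than $\delta$, and move the intermediate division points into $\mathcal N$. Each resulting segment lies within distance $2\delta$ of a point of the path, so it consists of psc metrics. After deleting loops, we have one of the tested polygons.

This procedure decides isotopy, which contradicts Theorem A. ∎

#### Relations to the work of Markov

As in [Ma], our manifolds arise by surgery on circles that depend on a word. Each one is presented by a semialgebraic framed link in a fixed closed manifold. In contrast to [Ma], the fundamental group never changes.

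*Proof of Theorem C.* Apply Proposition 3.1 with $j=n-3$, and fix a spin structure on the $n$-manifold $X$ and generators $\lambda_1,\dots,\lambda_t$ of $\pi_1X$.

Let $Q$ be a closed connected spin $n$-manifold with $\pi_1Q=\pi$, and let $\rho\colon\pi_1X\to\pi$ be a homomorphism. Define $Q(X,\rho)$ by surgery in $Q\#X$ on disjoint circles that represent the elements $\lambda_i\,\rho(\lambda_i)^{-1}$. Use the framings for which the spin structure extends over the trace. The result has fundamental group $\pi$, and it is spin bordant over $B\pi$ to $Q\sqcup(X,B\rho)$.

The framed link can be computed from $\rho$. The correct framings are found by evaluating the spin structure, a fixed class in the first $\mathbb Z/2$-cohomology of the frame bundle, on the corresponding loops of frames.

We claim that $Q(X,\rho)$ depends, up to diffeomorphism, only on the conjugacy class of $\rho$. Pushing the connected sum ball around a loop in $Q$ gives a spin diffeomorphism of $Q\#X$. It conjugates the free factor $\pi_1X$ by that loop and fixes the factor $\pi$. For a suitable loop it carries the link for $\rho$ to a link that is homotopic to the link for a given conjugate of $\rho$. Homotopic links of circles are isotopic since $n\ge4$, and the spin structure determines the framings up to homotopy. This proves the claim.

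Let $B$ be the boundary of a regular neighbourhood in $\mathbb R^{n+1}$ of a finite $2$-complex with fundamental group $\pi$. It has a psc metric by Theorem 2.2, and it is null-bordant over $B\pi$. For an integer $k\ge0$ put
$$Q=B(-X,\rho_1)\ \#\ k\,(S^2\times S^{n-2}),\qquad Z_w=Q(X,\rho_w).$$

The manifold $Z_1$ is spin bordant to $B$ over $B\pi$. If $n\ge5$, it has a psc metric by the bordism theorem [GL, RS]. If $n=4$, Kreck's theorem [Kr] shows that for large $k$ it is diffeomorphic to a connected sum of $B$ with copies of $S^2\times S^2$. It then has a psc metric as well. Fix such a $k$; it does not depend on $w$.

If $w=1$ in $G$, then $Z_w$ is diffeomorphic to $Z_1$ and has a psc metric. Otherwise, the fundamental class of $Z_w$ maps to
$$(\rho_w)_*[X]-(\rho_1)_*[X]\neq0,$$
and $Z_w$ has no psc metric by Theorem 2.5. An algorithm for the existence problem would therefore solve the word problem of $G$. ∎

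## 6 What Is Left Open

Theorem A does not cover dimensions four and five. Step 3 of its proof rests on Theorem 2.3, which requires $d\ge6$.

The proof also needs a fundamental group whose homology is not finitely generated. Our group is finitely presented, but Lemmas 3.2 and 3.3 exploit its infinite-dimensional third homology. If $B\pi$ has finite type, then its bordism groups are finitely generated, and the present method gives nothing. In particular, we do not know whether isotopy or concordance of psc metrics is decidable on the sphere $S^d$ for $d\ge4$.
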